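\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\kb}{{\mathcal B}}
\newcommand{\kh}{{\mathcal H}}
\newcommand{\kl}{{\mathcal L}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\kx}{{\mathcal X}}
\newcommand{\ky}{{\mathcal Y}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\ID}{{\mathbb D}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\pr}{{\rm pr}}

\begin{document}

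\title[Aspherical limits]{Smooth limits of aspherical projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Being K\"ahler is an open condition in a smooth family
$\kx\to\Delta$ of compact complex manifolds over the disc \cite{KS},
but it is not a closed one. Even when all $X_t$, $t\ne0$, are
projective, it takes a further hypothesis to conclude that the limit
$X_0$ is. A natural candidate is that the fibres be aspherical, i.e.\
have contractible universal cover. The background is the following:

$\bullet$ Hironaka found a non-K\"ahler limit of projective threefolds
\cite{Hi}. Positivity of the canonical bundle is no remedy. In
response to a question of Yau, Li has recently shown that limits of
canonically polarized manifolds are projective up to dimension three,
but need not be K\"ahler in any higher dimension \cite{Li}.

$\bullet$ Catanese proved that every deformation in the large of a
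complex torus is a complex torus \cite{Ca1}. For this circle of
problems, and for the r\^ole of aspherical varieties in moduli theory,
see also \cite{Ca2}.

$\bullet$ A limit of projective manifolds is Moishezon. This is due to
Popovici \cite{Po1,Po2}, see also Barlet \cite{Ba} and Rao--Tsai
\cite{RT}.

$\bullet$ A Moishezon manifold that is not projective contains a
rational curve. This was conjectured by Peternell and follows from work
of Shokurov and from \cite{BCHM}, see \cite{VP}.

\smallskip

An aspherical projective manifold contains no rational curves. Nothing
of the sort is clear for the limit, because without a K\"ahler class a
rational curve may well be null-homotopic. We shall prove that such
curves do not appear:

\smallskip

\noindent\emph{In every dimension, a smooth limit of aspherical
projective manifolds is projective.}

\smallskip

This is Theorem \ref{main}. It implies that every deformation in the
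large of an aspherical projective manifold of general type is
projective with ample canonical bundle (Corollary \ref{large}). No
assumption is made on the fundamental group or on the complex structure
of the universal cover. All we use is that the even rational cohomology
dies on the universal cover, and Example \ref{sharp} shows that one
cannot drop this even in a single degree.

The proof compares two dimensions. A non-projective limit $X_0$ of
dimension $n$ admits a contraction $X_0\to Y$, and for topological
reasons the pairs of distinct points that it identifies form a set of
dimension at most $n-1$ (Proposition \ref{small}). On the other hand,
the contraction extends to the $(n+1)$-dimensional total space, and
there the same set must have dimension at least $n$. Gaining a
dimension in the total space is a device familiar from holomorphic
symplectic geometry \cite{Ran,Wz}. For a projective contraction the
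lower bound would be the inequality of Ionescu and Wi\'sniewski
\cite{Io,Wi}, which is proved with rational curves of minimal degree.
Here there is no degree to minimize, and the main point of this note is
a proof of the bound for arbitrary proper maps (Theorem \ref{IW}). It
uses holomorphic discs in place of rational curves.

\section{Evenly aspherical manifolds}

Manifolds are connected, and a family is a smooth proper holomorphic
map with connected fibres. A rational curve is a non-constant
holomorphic map from $\IP^1$. For a holomorphic map $\pi:X\to Y$ we
write
$$R(\pi):=\{(x,x')\in X\times X\colon \pi(x)=\pi(x'),\ x\ne x'\}.$$

\begin{definition}
A compact complex manifold $X$ with universal cover $\widetilde X$ is
called evenly aspherical if the pull-back
$H^{2i}(X,\IQ)\to H^{2i}(\widetilde X,\IQ)$ is zero for all $i>0$.
\end{definition}

\begin{remark}\label{basic}
i) The condition is topological. If it holds for one fibre of a family
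over a connected base, then it holds for all of them.

ii) Let $X$ be evenly aspherical. Rational curves lift to
$\widetilde X$, so every line bundle has degree zero on them. If $X$ is
also K\"ahler, then it has no rational curves. More generally, no
compact analytic subset of positive dimension lifts to $\widetilde X$,
for its volume would be zero.
\end{remark}

\begin{examples}
i) Aspherical manifolds are evenly aspherical.

ii) So are manifolds whose rational cohomology ring is generated in
degree one, since $H^1(\widetilde X,\IQ)=0$.

iii) Let $X$ be a smooth complete intersection of odd dimension
$n\geq3$ in an evenly aspherical projective manifold. By the Lefschetz
theorems, classes of degree $<n$ come from the ambient manifold and
classes of degree $>n$ are divisible by the hyperplane class. Hence
$X$ is evenly aspherical.
\end{examples}

We shall use three properties of a resolution $q:V\to Y$ of a
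projective variety $Y$ that underlies a klt pair, with $V$ projective.
One has $Rq_*\ko_V=\ko_Y$, the fibres of $q$ are rationally chain
connected \cite{HM}, and $\pi_1(V)\to\pi_1(Y)$ is an isomorphism
\cite{Ta}.

\begin{lemma}\label{contraction}
Let $X$ be an evenly aspherical Moishezon manifold. Then there are
bimeromorphic holomorphic maps
$$V\stackrel{p}{\longrightarrow}X\stackrel{\pi}{\longrightarrow}Y,$$
with $V$ smooth projective and $Y$ normal projective, such that

{\rm i)} $\pi_*\ko_X=\ko_Y$ and $R^1\pi_*\ko_X=0$,

{\rm ii)} every fibre of $\pi$ lifts to $\widetilde X$, and

{\rm iii)} if $X$ is not projective, then $\pi$ contracts a rational
curve.
\end{lemma}

\begin{proof}
Choose a modification $\rho:W\to X$ with $W$ smooth and projective
\cite{Mo} and a general very ample divisor $H\subset W$. Put
$L:=\rho_*H$, so that $\rho^*L-H$ is effective. A rational curve
through a general point of $W$ would have positive degree on
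$\rho^*L$, which is excluded by Remark \ref{basic}. So $W$ is not
uniruled, and $K_W$ is pseudoeffective by \cite{BDPP}.

Let $\Theta:=\varepsilon\rho^*L$ with $\varepsilon>0$ small and
rational. Then $(W,\Theta)$ is klt and $K_W+\Theta$ is big. By
\cite[Thm.\ 1.2]{BCHM} such a pair has a log canonical model. This is
a birational projective klt pair $(Y,\Theta_Y)$ with $A:=K_Y+\Theta_Y$
ample, such that on a common projective resolution $r:V\to W$,
$q:V\to Y$ one has
$$r^*(K_W+\Theta)\sim_\IQ q^*A+E_1$$
with $E_1$ effective and $q$-exceptional. On the other hand,
$$K_W+\Theta\sim_\IQ\rho^*D+E_2,\qquad D:=K_X+\varepsilon L,$$
with $E_2$ effective and $\rho$-exceptional. For $m$ sufficiently
divisible, every member of $|m(K_W+\Theta)|$ contains $mE_2$, and the
fixed part of the pull-back of this system to $V$ is $mE_1$. Therefore
$r^*E_2\leq E_1$. With $p:=\rho\circ r$ we find that
$$E:=E_1-r^*E_2\sim_\IQ p^*D-q^*A$$
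is $q$-exceptional.

By Remark \ref{basic}, $E$ has degree zero on the rational curves in
the fibres of $q$. On a rationally chain connected projective scheme,
every curve is numerically a rational linear combination of rational
curves (see \cite[IV.3.13]{Ko}). Hence $E$ is numerically trivial over
$Y$, and $E=0$ by the negativity lemma. Thus $p^*D\sim_\IQ q^*A$, and
$q$ contracts every curve that $p$ contracts. The fibres of $p$ being
connected and projective, $q$ factors as $\pi\circ p$.

Now i) follows from $Rp_*\ko_V=\ko_X$ and $Rq_*\ko_V=\ko_Y$. Both $p$
and $q$ are isomorphisms on fundamental groups. So $\widetilde X$ is
the pull-back of the universal cover of $Y$, which gives ii). If $X$
is not projective, then $\pi$ is not finite. A fibre of positive
dimension is the image of a rationally chain connected fibre of $q$,
and iii) follows.
\end{proof}

The next result says that $\pi$ is small in the sense of intersection
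cohomology. The proof is the usual analysis of the highest summand in
the decomposition theorem (cf.\ \cite{dCM}).

\begin{proposition}\label{small}
In the situation of Lemma \ref{contraction} one has
$\dim R(\pi)\leq n-1$, where $n=\dim X$.
\end{proposition}

\begin{proof}
For an irreducible closed subvariety $S\subset Y$ let $m(S)$ be the
dimension of the fibre of $\pi$ over a general point of $S$. The
fibres are connected, so we have to show that $\dim S+2m(S)<n$
whenever $m(S)>0$. Suppose this fails. Among all $S$ with $m(S)>0$
choose one for which $r:=\dim S+2m(S)-n$ is maximal. Then $r\geq0$.
Write $m:=m(S)$.

Since $p$ is a proper map of degree one between manifolds, $\IQ_X$ is
a direct summand of $Rp_*\IQ_V$. By the decomposition theorem
\cite{BBD} for the projective morphism $q=\pi\circ p$, the complex
$Rq_*\IQ_V$ is a direct sum of shifted simple perverse sheaves. The
same is then true of its summand $R\pi_*\IQ_X$, say
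$$R\pi_*\IQ_X[n]\cong\bigoplus_j{\rm IC}(Z_j,\kl_j)[-r_j].$$
Taking stalks at a general point of $Z_j$ gives
$n+r_j-\dim Z_j\leq2m(Z_j)$. Hence $r_j\leq r$ for all $j$. (If
$m(Z_j)=0$, then even $r_j\leq0$.)

Let $S^\circ\subset S$ be a sufficiently small smooth dense Zariski
open subset. The contribution of the $j$th summand to
$\kl:=(R^{2m}\pi_*\IQ)|_{S^\circ}$ is
$$\kh^{r-r_j-\dim S}\big({\rm IC}(Z_j,\kl_j)\big)\big|_{S^\circ}.$$
By the support condition for intersection complexes this is zero unless
$Z_j=S$ and $r_j=r$. So $\kl$ is a semisimple local system, and
${\rm IC}(S,\kl)[-r]$ is a direct summand of $R\pi_*\IQ_X[n]$. Its
lowest hypercohomology group is $H^0(S^\circ,\kl)$. Therefore the
restriction map
\begin{equation}\label{onto}
H^{2m}(X,\IQ)\longrightarrow H^0(S^\circ,\kl)
\end{equation}
is surjective.

After shrinking $S^\circ$, there is an open subset of
$\pi^{-1}(S^\circ)_{\rm red}$ that is smooth of relative dimension $m$
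over $S^\circ$ and whose complement has fibres of dimension $<m$.
Integration over its fibres defines a surjection
$\kl\to\IQ_{S^\circ}$. As $\kl$ is semisimple, we get
$H^0(S^\circ,\kl)\ne0$. But the fibres of $\pi$ lift to $\widetilde X$
and $m>0$, so (\ref{onto}) is the zero map. This is a contradiction.
\end{proof}

\section{Holomorphic discs}

This section is local and does not depend on the previous one. Its
purpose is the following estimate.

\begin{theorem}\label{IW}
Let $\Pi:M\to Y$ be a proper bimeromorphic holomorphic map from a
complex manifold of dimension $N$ onto a normal complex space. Suppose
that some fibre of $\Pi$ contains a rational curve and has a
neighbourhood on which $c_1(M)$ vanishes rationally. Then
$$\dim R(\Pi)\geq N-1.$$
\end{theorem}

Equality holds, e.g., for a small resolution of a three-dimensional
node. The plan is as follows. A disc in $Y$ lifts to $M$, but in a
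family of discs the lift can jump, and we first make the given rational
curve cause such a jump. We then enlarge the family as much as possible
and estimate the size of the jumping locus from both sides.

Let $g:\IP^1\to M$ be the rational curve. After shrinking $Y$ we may
assume that $c_1(M)=0$ in $H^2(M,\IQ)$, that $Y$ is an irreducible
closed analytic subset of a ball in $\IC^r$, and that $\Pi\circ g=0$.
Choose a linear projection $\pr:\IC^r\to\IC^N$ such that the Jacobian
$$J:=dh_1\wedge\ldots\wedge dh_N\in H^0(M,K_M)$$
of $h:=\pr\circ\Pi$ is not identically zero. Fix a nowhere dense closed
analytic subset $\Sigma\subset Y$ that contains $\Pi(\{J=0\})$ and
outside of which $\Pi$ is an isomorphism. Then
$\pr:Y\setminus\Sigma\to\IC^N$ is locally biholomorphic.

We start with what is called a wedge in the literature on the Nash
problem (see e.g.\ \cite{FP}).

\begin{lemma}\label{wedge}
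There are holomorphic germs $w:(\IC^2,0)\to(Y,0)$ and
$\gamma_1,\gamma_2:(\IC,0)\to M$ such that
$$w(s,0)=\Pi(\gamma_1(s)),\quad w(0,z)=\Pi(\gamma_2(z)),\quad
\gamma_1(0)\ne\gamma_2(0),$$
and such that neither $\gamma_i$ maps into $\Pi^{-1}(\Sigma)$.
\end{lemma}

\begin{proof}
Identify the source of $g$ with the exceptional curve $C$ of the
blow-up of $0\in\IC^2$, in such a way that the points $c_1,c_2\in C$
given by the two axes have different images under $g$. Choose $k\geq1$
with $H^1(C,g^*T_M(j))=0$ for all $j\geq k-2$. Let $\gamma_i$ be any
germ with $\gamma_i(0)=g(c_i)$ that is constant modulo the $k$th power
of the parameter and does not map into $\Pi^{-1}(\Sigma)$.

Let $C_j$ be the $j$th infinitesimal neighbourhood of $C$. We construct
compatible maps $g_j:C_j\to M$ that agree with $\gamma_1$ and
$\gamma_2$ on the strict transforms of the axes. For $j<k$ compose $g$
with the projection of the blow-up onto $C$. For $j\geq k$ the
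obstruction to extending $g_{j-1}$ lies in $H^1(C,g^*T_M(j))=0$, and
the extensions form a torsor under $H^0(C,g^*T_M(j))$. This space
surjects onto the sum of the fibres at $c_1$ and $c_2$, so $g_j$ can be
adjusted along both axes.

As $H^0(C_j,\ko)=\IC[s,z]/(s,z)^{j+1}$, the maps $\Pi\circ g_j$ define
a formal solution $\hat w\in\IC[[s,z]]^r$ of the equations of $Y$. It
has the form
$$\hat w=\Pi(\gamma_1(s))+\Pi(\gamma_2(z))+sz\cdot(u_0+\hat u(s,z))$$
with $u_0\in\IC^r$ and $\hat u(0)=0$. The equations of $Y$ become
convergent equations in $(s,z,\hat u)$. By Artin's theorem \cite{Ar}, a
convergent system with a formal solution has a convergent one, and
this yields $w$.
\end{proof}

Let $\ID$ be the open unit disc. After rescaling $z$ we may assume that
$w$ is defined near $\{0\}\times\overline\ID$ and that
$w(0,z)\notin\Sigma$ for $|z|=1$.

By a \emph{disc} we shall mean a holomorphic map $\delta$ from a
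neighbourhood of $\overline\ID$ to $Y$ with
$\delta(\partial\ID)\cap\Sigma=\emptyset$. A disc meets $\Sigma$ at
only finitely many points of $\ID$, and it has a unique holomorphic
lift $\tilde\delta$ to $M$. Let $e(\delta)$ be the number of zeros in
$\ID$, counted with multiplicity, of the section $J\circ\tilde\delta$
of $\tilde\delta^*K_M$. Since $c_1(M)=0$, there is a flat
$C^\infty$-connection $\nabla$ on $K_M$, and the argument principle
gives
\begin{equation}\label{winding}
e(\delta)=\frac1{2\pi i}\int_{\partial\ID}
\tilde\delta^*\Big(\frac{\nabla J}{J}\Big).
\end{equation}
The right hand side only involves the boundary, where $\Pi$ is an
isomorphism. So $e(\delta)$ is locally constant in a family of discs,
whether or not the lifts vary continuously. This is the only use of the
assumption on $c_1(M)$.

Put $e:=e(w(0,\,\cdot\,))$. Let $Q$ be the vector space of polynomial
maps $\IC\to\IC^N$ of degree at most $e$, and let $P$ be a small
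polydisc around the origin in $\IC\times Q$. For $p=(s,a)\in P$ define
$$f_p(z):=\pr(w(s,z))+a(z).$$
On a thin annulus around $\partial\ID$ there is a unique map
$\delta_p$ to $Y\setminus\Sigma$ that is close to $w(0,\,\cdot\,)$ and
satisfies $\pr\circ\delta_p=f_p$. It is holomorphic in $(p,z)$. Let
$$P'\subset P$$
be the analytic subset on which all Laurent coefficients of negative
index of the $\IC^r$-valued function $\delta_p$ vanish. For $p\in P'$
the map $\delta_p$ extends over $\ID$. The extension takes values in
the ball by the maximum principle and then in $Y$ by the identity
theorem. Thus we have a holomorphic family of discs
$\delta:P'\times\ID\to Y$ with $\pr\circ\delta_p=f_p$. It contains the
$s$-axis, with $\delta_{(s,0)}=w(s,\,\cdot\,)$. By (\ref{winding}) we
may assume that $e(\delta_p)=e$ for all $p\in P'$.

The space $P'$ is an analytic relative of the finite-dimensional models
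of arc spaces in \cite{GK}. That its codimension is governed by the
order of the Jacobian is reminiscent of the change of variables formula
in \cite{DL}.

\begin{lemma}\label{lower}
Every irreducible component of $P'$ has dimension at least $\dim P-e$.
\end{lemma}

\begin{proof}
It suffices to bound the local dimension at an arbitrary $p\in P'$.
The graph of $\tilde\delta_p$ over a disc slightly larger than $\ID$ is
a Stein submanifold, and so has a Stein neighbourhood \cite{Siu}.
Extend a frame of $\tilde\delta_p^*T_M$ to vertical holomorphic vector
fields on this neighbourhood and compose their flows. One obtains a
holomorphic map $\sigma(z,\xi)\in M$, defined for $z$ near
$\overline\ID$ and $\xi\in\IC^N$ small, with
$\sigma(z,0)=\tilde\delta_p(z)$ and $\partial_\xi\sigma(z,0)$
invertible.

Let $\kb$ be the Banach space of continuous maps
$\overline\ID\to\IC^N$ that are holomorphic on $\ID$. Near
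$(0,p)\in\kb\times P$ consider the holomorphic map to $\kb$ given by
$$\Psi(\xi,p')(z):=h\big(\sigma(z,\xi(z))\big)-f_{p'}(z).$$
Its derivative with respect to $\xi$ at $(0,p)$ is multiplication by a
holomorphic matrix whose determinant has $e$ zeros in $\ID$ and none on
$\partial\ID$. This operator is injective, with closed image of
codimension $e$. Let $\lambda$ be a continuous projection of $\kb$ onto
the image. By the implicit function theorem, $\lambda\Psi=0$ has a
holomorphic solution $\xi=\xi_{p'}$ with $\xi_p=0$. Then
$\Psi(\xi_{p'},p')=0$ amounts to $e$ holomorphic equations in $p'$.

If $p'$ is a solution near $p$, then $\Pi(\sigma(z,\xi_{p'}(z)))$ and
$\delta_{p'}(z)$ agree on $\partial\ID$, as both are lifts of $f_{p'}$
close to $\delta_p$. The first of them extends over $\ID$, so
$p'\in P'$.
\end{proof}

Fix an irreducible component $S$ of $P'$ that contains the $s$-axis,
and let $d:=\dim S$. By the lemma,
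\begin{equation}\label{dimS}
d\geq\dim Q+1-e.
\end{equation}
Consider the graph of $\Pi^{-1}\circ\delta$ over the complement of
$\delta^{-1}(\Sigma)$ in $S\times\ID$, and let $\Gamma$ be the
normalization of its closure in $S\times\ID\times M$. The projection
$$\mu:\Gamma\longrightarrow S\times\ID$$
is proper and bimeromorphic, and its fibres are finite outside
$\delta^{-1}(\Sigma)$. Let $G\subset\Gamma$ be the closed analytic set
of points that are not isolated in their fibre.

\begin{lemma}\label{divisor}
The set $G$ has an irreducible component of codimension one in
$\Gamma$.
\end{lemma}

\begin{proof}
The closure of the graph of $\Pi^{-1}\circ w$ is a modification of a
smooth surface. Its fibre over the origin is connected and contains
$\gamma_1(0)\ne\gamma_2(0)$, so it has positive dimension. Since $S$
contains the $s$-axis, it follows that $G\ne\emptyset$.

Suppose $G$ has codimension at least two. By Zariski's main theorem,
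$\Gamma\setminus G$ is an open subset of $S^\nu\times\ID$, where
$S^\nu$ is the normalization of $S$. So it carries the vector field
$\partial/\partial z$. As $\Gamma$ is normal, this extends to a
derivation of $\ko_\Gamma$. For small times $\tau$ its flow is defined
near any fibre $\mu^{-1}(p,z)$, which is compact, and embeds it into
$\mu^{-1}(p,z+\tau)$. For small $\tau\ne0$ the latter is finite,
because $\delta_p(z+\tau)\notin\Sigma$. Hence all fibres of $\mu$ are
finite, contradicting $G\ne\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IW}]
Let $Z\subset S\times\ID$ be the image of a component of $G$ of
dimension $d$, and write $\dim Z=d-k$. Then $k\geq1$. For every
$(p,z)\in Z$ the fibre $\mu^{-1}(p,z)$ has dimension at least $k$ and
maps finitely to $M$, so that
\begin{equation}\label{fibre}
\dim\Pi^{-1}(\delta_p(z))\geq k.
\end{equation}

As $Z\subset\delta^{-1}(\Sigma)$, the projection $Z\to P$ has finite
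fibres. Hence some non-empty open part of $Z$ is the graph of a
holomorphic function $\zeta:T\to\ID$ on a locally closed submanifold
$T\subset P$ of dimension $d-k$. The meromorphic lift of
$\delta|_{T\times\ID}$ to $M$ is holomorphic outside an analytic subset
of codimension at least two. This subset is proper over $T$, so its
image in $T$ is analytic and nowhere dense. After shrinking $T$ we may
therefore assume that $\tilde\delta_p(z)$ is holomorphic in
$(p,z)\in T\times\ID$. Shrinking further, we may assume that
$$x:T\longrightarrow M,\qquad x(p):=\tilde\delta_p(\zeta(p)),$$
is a submersion onto a locally closed submanifold, of dimension $\ell$
say. By (\ref{fibre}), the fibre of $\Pi$ through any point of $x(T)$
has dimension at least $k\geq1$. Thus
\begin{equation}\label{pairs}
\dim R(\Pi)\geq\ell+k.
\end{equation}

Now fix $p\in T$. The tangent vectors to $T$ at $p$ that are
annihilated by $ds$, $d\zeta$, and $dx$ form a subspace
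$Q'\subset Q$ with
$$\dim Q'\geq d-k-\ell-2.$$
Differentiate $h\circ\tilde\delta_p=f_p$ in the direction of
$a\in Q'$. This gives $dh(\xi)=a$ for a holomorphic section $\xi$ of
$\tilde\delta_p^*T_M$ that vanishes at $\zeta(p)$. So $Q'$ maps to zero
in the cokernel of
$$dh:\tilde\delta_p^*T_M\otimes\ko_\ID(-\zeta(p))\longrightarrow
\ko_\ID^{\oplus N}.$$
Since $e(\delta_p)=e$, this cokernel has length $e+N$. By Cramer's rule
it is annihilated by a polynomial of degree $e+1$, and so $Q$ surjects
onto it. Together with (\ref{dimS}) this yields
$$d-k-\ell-2\leq\dim Q'\leq\dim Q-e-N\leq d-1-N.$$
Hence $\ell+k\geq N-1$, and (\ref{pairs}) finishes the proof.
\end{proof}

\section{Limits}

Combining the two estimates, we find that an evenly aspherical
Moishezon manifold cannot be made K\"ahler by a small deformation.

\begin{proposition}\label{open}
Let $X$ be an evenly aspherical Moishezon manifold that is not
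projective, and let $\kx\to T$ be a family over a complex space with
$X_0=X$. Then no fibre $X_t$ with $t$ near $0$ is K\"ahler.
\end{proposition}

\begin{proof}
Let $n=\dim X$ and let $\pi:X\to Y$ be as in Lemma \ref{contraction}.
For a map of compact complex spaces with $\pi_*\ko_X=\ko_Y$ and
$R^1\pi_*\ko_X=0$, every deformation of $X$ maps to a deformation of
$Y$ (see \cite[Prop.\ 11.4]{KM}). So, after shrinking $T$, there is a
proper holomorphic map $\Pi:\kx\to\ky$ over $T$ that restricts to $\pi$
over $0$.

We may assume that $\kx$ is topologically the product $X\times T$, with
covering $\widetilde\kx:=\widetilde X\times T$. Each fibre of $\pi$
lifts to $\widetilde\kx$, and hence so does a neighbourhood of it in
$\kx$. Since $\Pi$ is proper and $Y$ is compact, we can shrink $T$ so
that every fibre of $\Pi$ has a neighbourhood that lifts to
$\widetilde\kx$.

The set $T'\subset T$ of all $t$ for which $\Pi|_{X_t}$ is not finite
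is closed analytic and contains $0$. For $t\in T'$ the manifold $X_t$
is not K\"ahler, by Remark \ref{basic}. It remains to show that $T'$ is
a neighbourhood of $0$.

If it is not, pull back to a disc through $0$ that meets $T'$ only
there. We can thus assume that $T=\Delta$ and $T'=\{0\}$. Replace
$\ky$ by the Stein factorization of $\Pi$. Then $\ky$ is normal, the
fibres of $\Pi$ over $t\ne0$ are points, and those over $0$ are still
the fibres of $\pi$. In particular, $\Pi$ is bimeromorphic and
$$R(\Pi)=R(\pi).$$
One of the fibres contains a rational curve by Lemma
\ref{contraction}. The class $c_1(\kx)$ vanishes rationally on
$\widetilde\kx$, and therefore near this fibre. Theorem \ref{IW} with
$N=n+1$ gives $\dim R(\pi)\geq n$, which contradicts Proposition
\ref{small}.
\end{proof}

\begin{theorem}\label{main}
Let $\kx\to\Delta$ be a family of aspherical, or just evenly
aspherical, compact complex manifolds. If $X_t$ is projective for
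uncountably many $t$, e.g.\ for all $t\ne0$, then $X_t$ is projective
for all $t$.
\end{theorem}

\begin{proof}
All fibres are Moishezon (see Proposition \ref{Moi} in the appendix).
A Moishezon manifold is projective if and only if it is K\"ahler
\cite{Mo}, so the set of projective fibres is open by \cite{KS}. Its
complement is open by Proposition \ref{open}, and $\Delta$ is
connected.
\end{proof}

Recall that the deformations in the large of $X$ are the manifolds that
can be joined to $X$ by a finite chain of families over connected
complex spaces.

\begin{corollary}\label{large}
Let $X$ be an evenly aspherical projective manifold of general type.
Then every deformation in the large of $X$ is projective and has ample
canonical bundle.
\end{corollary}

\begin{proof}
There are no rational curves on $X$. So $K_X$ is nef, hence semiample,
and the map to the canonical model, having rationally chain connected
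fibres, is an isomorphism. Thus $K_X$ is ample.

Any two points of a connected complex space are joined by a chain of
discs, so it is enough to consider a family over $\Delta$ with one
fibre $X$. The canonical bundle is ample on the nearby fibres, and by
Theorem \ref{main} all fibres are projective. For $k\geq2$ the
inequality $h^0(X_t,kK_{X_t})\geq\chi(X,kK_X)$ holds on a non-empty
open subset of $\Delta$. It defines a closed analytic subset, so it
holds everywhere. Hence all fibres are of general type, and the first
paragraph applies to each of them.
\end{proof}

We finish with a limit of projective fourfolds $X_t$ that is not
K\"ahler, although $\pi_2(X_t)=\IZ/2\IZ$. For these fourfolds $H^2$
dies rationally on the universal cover, and by the hard Lefschetz
theorem so do $H^6$ and $H^8$. Thus the hypothesis of Theorem
\ref{main} fails only in degree four. The fourfolds are double
symmetroids, whose topology we control as Ottem and Rennemo do in
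\cite{OR}.

\begin{example}\label{sharp}
The set of $\varphi\in\Hom(\IC^4,\IC^3)$ for which
$\varphi^t\varphi$ has rank at least two has a complement of
codimension at least two, and so it is $2$-connected. The group
$\SO(3,\IC)$ acts on it freely with closed orbits. The quotient $F$ is
a smooth variety of dimension nine with $\pi_1(F)=0$ and
$\pi_2(F)=\IZ/2\IZ$. The map $\varphi\mapsto\varphi^t\varphi$ makes it
a finite double cover of the set of matrices of rank two or three in
$\Sym^2\IC^4$.

Let $A$ be an abelian fivefold and $L$ a sufficiently ample line
bundle. Letting $\varphi$ take values in $L$ gives an $F$-bundle
$U\to A$ with a quasi-finite map
$$U\longrightarrow\Sym^2\IC^4\otimes L^2\subset
\IP\big(H^0(A,L^2)^*\oplus\Sym^2\IC^4\big).$$
For a symmetric matrix $q$ of sections of $L^2$, let $X_q\subset U$ be
the preimage of $q(A)$. Equivalently, $X_q$ is the preimage of a linear
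subspace of codimension ten, namely the graph of $q$. A general $q$ has
rank at least two everywhere, since the matrices of smaller rank have
codimension six. Then $X_q$ is a smooth fourfold which is finite over
$A$, and hence projective. The Lefschetz theorem for a general linear
section of a quasi-finite map from a smooth variety \cite[II.1.2]{GM}
says that $\pi_i(X_q)\cong\pi_i(U)$ for $i<4$. So $X_q$ is connected
and $\pi_2(X_q)=\IZ/2\IZ$.

Now fix $a\in A$ and trivialize $L$ near $a$. Prescribe the first jet
of $q_0$ at $a$, such that $q_0(a)={\rm diag}(1,0,0,0)$ and the lower
right $3\times3$ block of $dq_0$ identifies $T_aA$ with the traceless
symmetric matrices. Take $q_0$ general with this jet. Away from $a$ it
has rank at least two and is transverse to the map from $U$. Put
$q_t:=q_0+tq_1$, with $q_1$ general and scaled so that its lower right
block at $a$ has trace one. For small $t$ the $X_{q_t}$ then form a
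family, except over the point $(a,0)\in A\times\Delta$.

Near this point, completing the square turns $q_t$ into $1\oplus s$.
The entries of the symmetric $3\times3$ matrix $s$ are local
coordinates on $A\times\Delta$, and $t={\rm tr}(s)+O(|s|^2)$. Using
$\SO(3,\IC)$ to normalize the first column of $\varphi$ leaves the
group $\SO(2,\IC)\cong\IC^*$. In isotropic coordinates the total space
is then, for $s\ne0$ small,
$$\{(x,y)\in\IC^3\times\IC^3\colon x\ne0,\ y\ne0\}/\IC^*,\qquad
s=xy^t+yx^t,$$
where $\IC^*$ acts with weights $1$ and $-1$. We add the plane $\IP^2$
given by $x\ne0$, $y=0$. The result is a manifold $\kx$ that is proper
over $A\times\Delta$, and $t=2\,x\cdot y+O(|y|^2)$ is submersive along
the plane. So, after shrinking $\Delta$, we have a family
$\kx\to\Delta$ with $X_t=X_{q_t}$ for $t\ne0$ and $\IP^2\subset X_0$.
Since $\pi_2(X_0)$ is finite, the lines in this plane are torsion in
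homology, and $X_0$ is not K\"ahler.
\end{example}

\begin{remark}
We do not know whether an aspherical Moishezon manifold is always
projective. By Proposition \ref{open}, a counterexample cannot be a
limit of K\"ahler manifolds. Nor do we treat limits of aspherical
K\"ahler manifolds when the limit is not Moishezon.
\end{remark}

\section{Appendix}

For the following result, and for the use of Gauduchon metrics and
cycle spaces in its proof, see \cite{Po1,Po2,Ba,RT}. As the hypotheses
differ from one reference to the next, we include a complete argument.
The necessary volume bound is obtained by averaging over circles.

\begin{proposition}\label{Moi}
Let $f:\kx\to\Delta$ be a family with uncountably many projective
fibres. Then all its fibres are Moishezon.
\end{proposition}

\begin{proof}
We may assume that the fibres have dimension $n\geq2$. The group
$H^2(\kx,\IZ)\cong H^2(X_t,\IZ)$ is countable, so one class $c$ is
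ample on uncountably many fibres. Let $c'$ be its image in
$H^2(\kx,\ko)=H^0(\Delta,R^2f_*\ko)$. Outside a discrete set,
$R^2f_*\ko$ is locally free and commutes with base change. Hence the
support $\Lambda\subset\Delta$ of $c'$ is discrete.

Over $\Delta\setminus\Lambda$ we have $c=c_1(\kl)$ for a line bundle
$\kl$. The polynomial $\chi(k):=\chi(X_t,\kl^k)$ is independent of $t$
and has degree $n$. For a suitable $k_0$, uncountably many fibres
satisfy $h^0(X_t,\kl^k)=\chi(k)>0$ for all $k\geq k_0$. By
semicontinuity, $h^0(X_t,\kl^k)\geq\chi(k)$ for all $k\geq k_0$ and all
$t\notin\Lambda$. These fibres are therefore Moishezon, and it suffices
to show that $\Lambda$ is empty.

Suppose not. Restrict to a small disc around a point of $\Lambda$, with
coordinate $t$ centred there, so that $t^lc'=0$ for some $l>0$. If the
closed real $2$-form $\alpha$ represents $c$, then
$t^l\alpha^{0,2}=\bar\partial\beta$ for a smooth $(0,1)$-form $\beta$
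on $\kx$. For $t\ne0$ the form
$$\theta_t:=\big(\alpha-2\,{\rm Re}(t^{-l}d\beta)\big)\big|_{X_t}$$
is closed, real, of type $(1,1)$, and represents $c$. Choose Hermitian
forms $\omega_t$ on $X_t$ with $\partial\bar\partial\omega_t^{n-1}=0$,
depending smoothly on $t$ near $0$ (see \cite[Sect.\ 2]{Po1}). Then
$$v(t):=\int_{X_t}\theta_t\wedge\omega_t^{n-1}
=b(t)-2\,{\rm Re}\big(t^{-l}a(t)\big),$$
where $a$ and $b$ are smooth across $0$. Expand $a$ in $t$ and $\bar t$
up to an error $O(|t|^l)$. Each monomial $t^{i-l}\bar t^j$ with
$i+j<l$ has mean zero on every circle around $0$. So the means of $v$
over small circles are bounded, and there is a sequence $0\ne t_j\to0$
along which $v$ is bounded above.

Pick divisors $D_j\subset X_{t_j}$ in $|\kl^{k_0}|$. The
$\partial\bar\partial$-lemma holds on the Moishezon manifold
$X_{t_j}$, and so $\int_{D_j}\omega_{t_j}^{n-1}=k_0v(t_j)$. Cycles of
bounded volume in a compact subset of $\kx$ form a relatively compact
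subset of the cycle space (see \cite{BM}). Thus a subsequence of the
$D_j$ converges, in the complex space of relative $(n-1)$-cycles of
$\kx\to\Delta$, to a cycle in $X_0$. Through this point there is a
holomorphic disc $\Delta'$ in the relative cycle space on which $t$ is
not constant. After shrinking, $\Delta'\to\Delta$ is finite.

The cycles parametrized by $\Delta'$ sweep out a divisor of class
$k_0c$ in $\kx':=\kx\times_\Delta\Delta'$. Hence $c'$ maps to zero in
$H^2(\kx',\ko)$. But the trace makes $\ko_\kx$ a direct summand of the
direct image of $\ko_{\kx'}$, so $c'$ vanishes near $0$. This
contradicts $0\in\Lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} M.\ Artin, \emph{On the solutions of analytic equations},
Invent.\ Math.\ 5 (1968).

\bibitem{Ba} D.\ Barlet, \emph{Two semi-continuity results for the
algebraic dimension of compact complex manifolds}, J.\ Math.\ Sci.\
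Univ.\ Tokyo 22 (2015).

\bibitem{BM} D.\ Barlet, J.\ Magn\'usson, \emph{Cycles analytiques
complexes I, II}, Cours Sp\'ecialis\'es, Soc.\ Math.\ France.

\bibitem{BBD} A.\ Beilinson, J.\ Bernstein, P.\ Deligne,
\emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BCHM} C.\ Birkar, P.\ Cascini, C.\ Hacon, J.\ McKernan,
\emph{Existence of minimal models for varieties of log general type},
J.\ Amer.\ Math.\ Soc.\ 23 (2010).

\bibitem{BDPP} S.\ Boucksom, J.-P.\ Demailly, M.\ P\u aun,
T.\ Peternell, \emph{The pseudo-effective cone of a compact K\"ahler
manifold and varieties of negative Kodaira dimension}, J.\ Algebraic
Geom.\ 22 (2013).

\bibitem{Ca1} F.\ Catanese, \emph{Deformation in the large of some
complex manifolds, I}, Ann.\ Mat.\ Pura Appl.\ 183 (2004).

\bibitem{Ca2} F.\ Catanese, \emph{Topological methods in moduli
theory}, Bull.\ Math.\ Sci.\ 5 (2015).

\bibitem{dCM} M.\ de Cataldo, L.\ Migliorini, \emph{The Hodge theory of
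algebraic maps}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 38 (2005).

\bibitem{DL} J.\ Denef, F.\ Loeser, \emph{Germs of arcs on singular
algebraic varieties and motivic integration}, Invent.\ Math.\ 135
(1999).

\bibitem{FP} J.\ Fern\'andez de Bobadilla, M.\ Pe Pereira, \emph{The
Nash problem for surfaces}, Ann.\ of Math.\ 176 (2012).

\bibitem{GM} M.\ Goresky, R.\ MacPherson, \emph{Stratified Morse
theory}, Springer (1988).

\bibitem{GK} M.\ Grinberg, D.\ Kazhdan, \emph{Versal deformations of
formal arcs}, Geom.\ Funct.\ Anal.\ 10 (2000).

\bibitem{HM} C.\ Hacon, J.\ McKernan, \emph{On Shokurov's rational
connectedness conjecture}, Duke Math.\ J.\ 138 (2007).

\bibitem{Hi} H.\ Hironaka, \emph{An example of a non-K\"ahlerian
complex-analytic deformation of K\"ahlerian complex structures}, Ann.\
of Math.\ 75 (1962).

\bibitem{Io} P.\ Ionescu, \emph{Generalized adjunction and
applications}, Math.\ Proc.\ Cambridge Philos.\ Soc.\ 99 (1986).

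\bibitem{KS} K.\ Kodaira, D.\ Spencer, \emph{On deformations of complex
analytic structures, III}, Ann.\ of Math.\ 71 (1960).

\bibitem{Ko} J.\ Koll\'ar, \emph{Rational curves on algebraic
varieties}, Springer (1996).

\bibitem{KM} J.\ Koll\'ar, S.\ Mori, \emph{Classification of
three-dimensional flips}, J.\ Amer.\ Math.\ Soc.\ 5 (1992).

\bibitem{Li} M.-L.\ Li, \emph{Smooth limits of stable manifolds},
arXiv:2610.23457.

\bibitem{Mo} B.\ Moishezon, \emph{On $n$-dimensional compact varieties
with $n$ algebraically independent meromorphic functions}, Amer.\
Math.\ Soc.\ Transl.\ 63 (1967).

\bibitem{OR} J.\ C.\ Ottem, J.\ V.\ Rennemo, \emph{Fano varieties with
torsion in the third cohomology group}, J.\ Reine Angew.\ Math.\
(2024).

\bibitem{Po1} D.\ Popovici, \emph{Deformation limits of projective
manifolds: Hodge numbers and strongly Gauduchon metrics}, Invent.\
Math.\ 194 (2013).

\bibitem{Po2} D.\ Popovici, \emph{Adiabatic limit and deformations of
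complex structures}, arXiv:1901.04087.

\bibitem{Ran} Z.\ Ran, \emph{Hodge theory and deformations of maps},
Compositio Math.\ 97 (1995).

\bibitem{RT} S.\ Rao, I-H.\ Tsai, \emph{Deformation limit and
bimeromorphic embedding of Moishezon manifolds}, Commun.\ Contemp.\
Math.\ 23 (2021).

\bibitem{Siu} Y.-T.\ Siu, \emph{Every Stein subvariety admits a Stein
neighborhood}, Invent.\ Math.\ 38 (1976).

\bibitem{Ta} S.\ Takayama, \emph{Local simple connectedness of
resolutions of log-terminal singularities}, Internat.\ J.\ Math.\ 14
(2003).

\bibitem{VP} D.\ Villalobos-Paz, \emph{Moishezon spaces and
projectivity criteria}, arXiv:2105.14630.

\bibitem{Wz} J.\ Wierzba, \emph{Contractions of symplectic varieties},
J.\ Algebraic Geom.\ 12 (2003).

\bibitem{Wi} J.\ Wi\'sniewski, \emph{On contractions of extremal rays
of Fano manifolds}, J.\ Reine Angew.\ Math.\ 417 (1991).

\end{thebibliography}

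\end{document}
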